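# Logarithmic motives are invariant under all admissible blow-ups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binda, Park and Østvær proved that a $(\mathbb P^\bullet,\mathbb P^{\bullet-1})$-invariant strict Nisnevich sheaf of spectra on normal crossing pairs is invariant under blow-ups along smooth centers in the boundary. We prove that it is invariant under every proper morphism of such pairs that is an isomorphism on interiors. The base is an arbitrary quasi-compact and quasi-separated scheme. The statement was previously known over perfect fields admitting resolution of singularities.

## 1. Introduction

Logarithmic motivic homotopy theory [BPØ] studies smooth schemes with a normal crossing boundary, using $\square=(\mathbb P^1,\infty)$ in place of the affine line. Its main structural theorem [BPØ, Theorem 1.3.1] states that, for a quasi-compact and quasi-separated scheme $S$,
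$$\mathrm{logSH}^{\rm eff}(S)\simeq \mathrm{Shv}_{sNis}(\mathrm{SmlSm}/S,\mathrm{Spt})[\square^{-1},\mathrm{SmAdm}^{-1}]\simeq \mathrm{Shv}_{sNis}(\mathrm{SmlSm}/S,\mathrm{Spt})[(\mathbb P^\bullet,\mathbb P^{\bullet-1})^{-1}].$$
The class $\mathrm{SmAdm}$ is generated by blow-ups along smooth centers that lie in the boundary and have normal crossings with it. This paper removes the restriction on the centers.

### 1.1. Why go beyond smooth centers?

Write $X^\circ=X-\partial X$. A morphism $Y\to X$ in $\mathrm{SmlSm}/S$ is an *admissible blow-up* if it is proper and $Y^\circ\to X^\circ$ is an isomorphism. Let $\mathrm{Adm}$ denote this class.

A cohomology theory of pairs should not notice such a change of boundary. If the theory is $\mathbb A^1$-invariant, it only sees $X^\circ$, and there is nothing to prove. For other theories, the known argument dominates $Y\to X$ by a morphism in $\mathrm{SmAdm}$. This requires resolution of singularities, and the result is stated over perfect fields that admit it [BPØ, Theorem 3.2.21].

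### 1.2. Outline and main results

**Theorem 1.2.1** (Theorem 4.3.1, Corollary 4.3.2). *Let $S$ be a quasi-compact and quasi-separated scheme. Every admissible blow-up in $\mathrm{SmlSm}/S$ is an equivalence in $\mathrm{logSH}^{\rm eff}(S)$. Hence there are symmetric monoidal equivalences*
$$\mathrm{logSH}^{\rm eff}(S)\simeq \mathrm{Shv}_{sNis}(\mathrm{SmlSm}/S,\mathrm{Spt})[\square^{-1},\mathrm{Adm}^{-1}]\simeq \mathrm{Shv}_{sNis}(\mathrm{SmlSm}/S,\mathrm{Spt})[(\mathbb P^\bullet,\mathbb P^{\bullet-1})^{-1}].$$

The base may be singular, nonreduced, or of mixed characteristic. We use no transfers, and we invert neither $\mathbb P^1$ nor any prime. For example, logarithmic $\mathrm{THH}$, $\mathrm{TC}^-$, $\mathrm{TP}$ and $\mathrm{TC}$ are invariant under all admissible blow-ups over every base.

It suffices to treat $\mathbb A^1$-contractible theories $F$, those whose identity is $\mathbb A^1$-homotopic to zero. In §2 we show that such a theory is determined by its values on polynomial algebras. This gives a well-behaved extension $\widetilde F$ to singular log schemes. In §3 we compute $\widetilde F$ on the Riemann–Zariski space $X^{\rm val}$, the limit of all blow-ups of $X$ with center in the boundary.

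**Theorem 1.2.2** (Theorem 3.4.1). *Let $\Lambda$ be a finitely generated ring, let $F\in\mathrm{logSH}^{\rm eff}(\operatorname{Spec}\Lambda)$ be $\mathbb A^1$-contractible, and let $V$ be a $\Lambda$-algebra that is a valuation ring of a finitely generated field. Then $\widetilde F(X)\simeq\widetilde F(X^{\rm val})$ for every $X\in\mathrm{SmlSm}/V$.*

An admissible blow-up does not change $X^{\rm val}$, so this settles the problem after base change to $V$. In §4 we descend from valuation rings to an arbitrary base.

### 1.3. Discussion of earlier work

The closest result is due to Chen [Ch, Theorem 9.5], who showed that strict Nisnevich descent and $\square$-invariance already imply $(\mathbb P^\bullet,\mathbb P^{\bullet-1})$-invariance. That theorem weakens the hypothesis of [BPØ, Theorem 1.3.1], while ours strengthens the conclusion. We do not use Chen's theorem. Combined with it, Theorem 1.2.1 shows that *every $\square$-invariant strict Nisnevich sheaf of spectra on $\mathrm{SmlSm}/S$ inverts $\mathrm{Adm}$*.

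Several particular theories have been treated by duality. Chatzistamatiou and Rülling [CR] proved birational invariance for the cohomology of the structure sheaf. Annala, Hoyois and Iwasa [AHI, Theorem 1.7] and Park [P2, Theorem C] proved that the log crystalline cohomology of a projective pair over a perfect field depends only on its interior. Toric admissible blow-ups are studied in [P1, §2].

Our proof borrows the following ideas.

- Fibering a polydisc into curves goes back to Bartenwerfer [Ba].
- Ordering polynomials by degree and dividing with remainder is the method of key polynomials of MacLane and Vaquié [Mac, Va]. Its toric interpretation is due to Teissier [Tei]. See [Po, Mae] for related results on valuation rings.
- The spaces $X^{\rm val}$ are relative Riemann–Zariski spaces in the sense of Temkin [Tem].
- Derived base change of blow-ups is used as in Kerz–Strunk–Tamme [KST].

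Two nearby statements are not proved here. We do not treat the unstable category $\mathrm{logH}(S)$. We also do not remove resolution of singularities from [BPØ, Proposition 4.0.14], whose site contains singular compactifications. In particular, Theorem 1.2.1 compares two compactifications only when admissible blow-ups connect them.

### 1.4. Notation and background

We regard objects of $\mathrm{logSH}^{\rm eff}(S)$ as presheaves of spectra on $\mathrm{SmlSm}/S$. By the theorem quoted above, they are the presheaves satisfying strict Nisnevich excision and $(\mathbb P^\bullet,\mathbb P^{\bullet-1})$-invariance, and they invert $\mathrm{SmAdm}$. Their colimits are computed objectwise. We write $\mathbb A_{\mathbb N}=(\mathbb A^1,0)$ and $\mathbb G_m^{\log}=(\mathbb P^1,0+\infty)$.

We use the following facts, where $F\in\mathrm{logSH}^{\rm eff}(S)$.

* **(F1)** $F$ takes the blow-up square of a closed immersion in $\mathrm{Sm}/S$ to a cartesian square [BPØ, Theorem 3.3.7].
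* **(F2)** For a smooth divisor $Z$ in $X\in\mathrm{Sm}/S$, there is a fiber sequence $F(\mathrm{Th}(N_ZX))\to F(X)\to F(X,Z)$. It is natural for morphisms $X'\to X$ such that $Z\times_XX'$ is a smooth divisor [BPØ, Theorem 1.3.5].
* **(F3)** If $F$ is $\mathbb A^1$-invariant, then $F(X)\simeq F(X^\circ)$; see [BPØ, Remark 4.0.9]. Indeed, the standard cover of $\square$ gives $F(W\times\mathbb A_{\mathbb N})\simeq F(W\times\mathbb G_m)$, and excision removes the boundary components one at a time.
* **(F4)** On a spectral space of finite Krull dimension, equivalences of sheaves of spectra are detected on stalks [CM, Theorem 3.12].

We also use that global sections on a spectral space commute with colimits of sheaves of spectra and with passage to cofiltered limits of spectral spaces.

Until §4.3, $\Lambda$ is a finitely generated ring and $S=\operatorname{Spec}\Lambda$.

## 2. Extension to singular log schemes

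In this section we extend $\mathbb A^1$-contractible theories beyond $\mathrm{SmlSm}/S$ and approximate them by theories that are bounded below.

### 2.1. $\mathbb A^1$-contractible theories

**Definition 2.1.1.** A presheaf of spectra $G$ on $\mathrm{SmlSm}/S$ is *$\mathbb A^1$-contractible* if there is a map $G\to G(-\times\mathbb A^1)$ whose restrictions to $0$ and $1$ are homotopic to $0$ and $\mathrm{id}$.

Such a presheaf satisfies $|G(X\times\Delta^\bullet)|\simeq0$, where $\Delta^\bullet$ is the algebraic simplex.

**Lemma 2.1.2.** *Every $F\in\mathrm{logSH}^{\rm eff}(S)$ maps to an $\mathbb A^1$-invariant object, with cofiber a colimit of $\mathbb A^1$-contractible objects.*

*Proof.* Take $F\to|F(-\times\Delta^\bullet)|$. The homotheties of $\mathbb A^n$ contract $F(-\times\mathbb A^n)/F$. ∎

**Lemma 2.1.3.** *Let $F\in\mathrm{logSH}^{\rm eff}(S)$ and $W\in\mathrm{SmlSm}/S$.*

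1. *The restrictions $F(W\times\mathbb A^1)\to F(W\times(\mathbb A^1-\{0,1\}))$ and $F(W\times\mathbb A_{\mathbb N})\to F(W\times\mathbb G_m)$ are injective on homotopy groups.*
2. *Every $c\in\pi_*F(W\times\mathbb G_m)$ is uniquely a sum $c^++c^-$, where $c^+\in\pi_*F(W\times\mathbb A^1)$ vanishes on $W\times0$ and $c^-\in\pi_*F(W\times(\square-0))$.*

*Proof.* We omit $W$. A class $a$ in the first kernel extends to a class $\tilde a$ on $\mathbb P^1$ that vanishes on $\mathbb P^1-\{0,1\}$. Pulling back to $\square$ shows that $a$ is constant. Pulling back to $(\mathbb P^1,1)\cong\square$ gives $a|_0=\tilde a|_\infty=0$.

A class in the second kernel extends to a class on $(\mathbb P^1,0)\cong\square$ that vanishes at $1$, so it is zero.

Part (2) is the Mayer–Vietoris sequence for $\square=\mathbb A^1\cup(\square-0)$, split by the zero section. ∎

### 2.2. Animation

**Construction 2.2.1.** Let $\mathrm{Poly}$ be the category of pre-log $\Lambda$-algebras $(\Lambda[x_1,\dots,x_m,u_1,\dots,u_r],\mathbb N^r)$, where $\mathbb N^r$ is generated by the $u_i$. Its free completion under sifted colimits is the $\infty$-category of animated pre-log $\Lambda$-algebras; see [BLPØ].

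For a presheaf $G$ on $\mathrm{SmlSm}/S$, let $LG$ be the extension of $G|_{\mathrm{Poly}}$ that preserves sifted colimits. It is a left Kan extension, so it comes with natural maps
$$LG(\Gamma(X,\mathcal O_X),\Gamma(X,\mathcal M_X))\to G(X).$$
We write $LG(R)=LG(R,0)$.

For the rest of §2, $F\in\mathrm{logSH}^{\rm eff}(S)$ is $\mathbb A^1$-contractible, and $G$ is either $F$ or an objectwise truncation $\tau_{\ge n}F$. Thus $G$ is $\mathbb A^1$-contractible. We repeatedly use the following observation.

> $(*)$ Suppose that $F$ takes a square to a cartesian square in which one of the maps out of the initial corner is injective on homotopy groups. Then the Mayer–Vietoris sequence breaks into short exact sequences, so $G$ also takes the square to a cartesian square.

For $(A,\mathbb N^r)\in\mathrm{Poly}$, call $h\in A$ *faithful* if restriction from $W\times\operatorname{Spec}(A,\mathbb N^r)$ to $\{h\ne0\}$ is injective on $\pi_*F$ for every $W$. By Lemma 2.1.3, every variable is faithful, and so is $x_1(1-x_1)$. A divisor of a faithful element is faithful.

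**Proposition 2.2.2.** *The map $LG(R,\mathbb N^r)\to G(\operatorname{Spec}(R,\mathbb N^r))$ is an equivalence in each of the following cases.*

1. *$G=F$ and $R$ is smooth over $\Lambda[\mathbb N^r]$.*
2. *$R=A[1/h]$, where $(A,\mathbb N^r)\in\mathrm{Poly}$ and $h$ is faithful.*

*Proof.* All schemes in this proof are smooth over $\Lambda[\mathbb N^r]$ and carry the log structure defined by $\mathbb N^r$. Given functions $f=(f_1,\dots,f_c)$ on $U$, consider the bar construction for
$$\mathcal O_U/\!/f=\mathcal O_U\otimes^L_{\mathbb Z[z_1,\dots,z_c]}\mathbb Z,\qquad z_i\mapsto f_i.$$
It defines a cosimplicial $U$-scheme $U\times\mathbb A^{c\bullet}$. Put $G(U;f)=|G(U\times\mathbb A^{c\bullet})|$.

For $U=\operatorname{Spec}R'$, extend $G$ by sifted colimits from polynomial $R'$-algebras. Then $G(U;f)$ is the value of this extension at $R'/\!/f$. This has three consequences.

* (a) If $f$ generates the unit ideal, then $G(U;f)\simeq0$, since the functions on $U\times\Delta^\bullet$ also resolve the zero ring.
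* (b) If $U=Z\times\mathbb A^c$ with $Z$ affine and $f$ is the second projection, then $G(U;f)\simeq G(Z)$.
* (c) If $R'$ is polynomial over $\Lambda[\mathbb N^r]$, then $G(U;f)\simeq LG(R'/\!/f,\mathbb N^r)$.

(1) A smooth algebra is a retract of a standard smooth one [St, Tag 07CH]. So assume that $Z=\operatorname{Spec}R$ is the transversal zero locus of $f$ in an affine space $U$ over $\Lambda[\mathbb N^r]$. The functor $U'\mapsto F(U';f)$ on étale $U$-schemes satisfies Nisnevich excision. By (a), it vanishes on those that miss $Z$. It is therefore unchanged by passing to an étale neighborhood of $Z$.

Some étale neighborhood has a retraction $\sigma$ onto $Z$ [St, Tag 07M7]. After shrinking, $(\sigma,f)$ makes it an étale neighborhood of the zero section of $Z\times\mathbb A^c$. Hence (b) and (c) prove the claim.

(2) Take $U=\operatorname{Spec}A[y]$ and $f=hy-1$. Observation $(*)$ applies to the cover by $\{h\ne0\}$ and $\{f\ne0\}$, and to its products with affine spaces. By (a), $G(U;f)\simeq G(\{h\ne0\};f)$. Since $\{h\neq0\}=\operatorname{Spec}A[1/h][f]$, we conclude by (b) and (c). ∎

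**Proposition 2.2.3.**

1. *Let $(R,M)$ be an animated pre-log $\Lambda$-algebra, and let $U$ be a monoid mapping to the units of $R$. Then $LG(R,M)\simeq LG(R,M\oplus U)$.*
2. *For discrete $(R,M)$, the functor $R'\mapsto LG(R',M)$ is a Nisnevich sheaf on étale $R$-algebras.*

*Proof.* (1) Resolving $U$ by free monoids reduces us to $U=\mathbb N$. Both sides then preserve sifted colimits of pre-log $\Lambda[t^{\pm1}]$-algebras $(R,M)$. On polynomial ones, Proposition 2.2.2(2) identifies them with the value of $G$ on the same log scheme.

(2) We have $LG(0,M)\simeq0$ by (a) and (c) above and by resolving $M$. Consider the Nisnevich squares with corners $B,B',B[1/g],B'[1/g]$ in the following two cases.

* $B=\mathbb Z[t]$, $B'=B[1/(1-t)]$, and $g=t$.
* $B=\mathbb Z[a_0,a_2,\dots,a_n]$ with $n\ge3$, $B'=(B[x]/p)[1/(qp')]$, and $g=a_0$. Here $q=1+a_2x+\dots+a_nx^{n-1}$ and $p=a_0+xq$.

Every corner is a polynomial ring with a faithful element inverted. In the second case, $B[x]/p=\mathbb Z[x,a_2,\dots,a_n]$, and $B'[1/g]$ is obtained by inverting $xqp'$. Once $x$ is inverted, $(q,p')$ can replace $(a_2,a_3)$ as coordinates, since this affine change has determinant $x^3$. So $xqp'$ is faithful by Lemma 2.1.3.

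By $(*)$ and Proposition 2.2.2(2), $LG$ takes the base change of these squares to any polynomial pre-log $(\Lambda\otimes B)$-algebra to a cartesian square. By sifted colimits, the same holds for every base change. The associated covers split over the three other corners, so $LG(-,M)$ has Čech descent for them. It is thus a sheaf for the topology they generate [Ho, Corollary C.2].

A nonzero ring over which all covers of the first type split is local. If those of the second type split too, it is henselian. By Deligne's theorem on the existence of enough points, the generated topology is the Nisnevich topology. ∎

**Construction 2.2.4.** A *log space* is a spectral space $Z$ of finite Krull dimension, locally ringed in $\Lambda$-algebras, with a log structure. Let $\mathcal G_Z$ be the sheafification of
$$U\mapsto LG(\mathcal O_Z(U),\mathcal M_Z(U)),$$
and put $\widetilde G(Z)=\Gamma(Z,\mathcal G_Z)$. The stalk of $\mathcal G_Z$ at $z$ is $LG(\mathcal O_z,\mathcal M_z)$. By (F4), $\widetilde G$ takes cofiltered limits of log spaces of bounded dimension, with spectral transition maps, to colimits. When $G=F$ we write $\mathcal F_Z$.

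**Proposition 2.2.5.** *If $M$ is integral and $R$ has finite Krull dimension, then $LG(R,M)\simeq\widetilde G(\operatorname{Spec}(R,M))$. Consequently $\widetilde G$ satisfies strict Nisnevich excision on log schemes locally of this form, and $\widetilde F\simeq F$ on $\mathrm{SmlSm}/S$.*

*Proof.* By Proposition 2.2.3(2), $R[1/g]\mapsto LG(R[1/g],M)$ defines a sheaf. We compare it with $\mathcal G$ on stalks, so assume that $R$ is local.

The logification of $M$ is $M\oplus_UR^\times$, where $U$ is the preimage of $R^\times$. This is a homotopy pushout, because $M\oplus_UU^{\rm gp}$ is a localization of $M$ on which $U^{\rm gp}$ acts freely. Hence it is the realization of $M\oplus U^{\oplus\bullet}\oplus R^\times$, and Proposition 2.2.3(1) applies.

The consequences follow from Propositions 2.2.3(2) and 2.2.2(1). ∎

### 2.3. Truncations

**Proposition 2.3.1.** *The object $F$ is a colimit of objects $F_n\in\mathrm{logSH}^{\rm eff}(S)$ such that, for each $n$ and $X$, the spectra $F_n(X\times\mathbb A^m)$ are bounded below uniformly in $m$.*

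*Proof.* Let $F_n$ be the restriction of $\widetilde G$ to $\mathrm{SmlSm}/S$, for $G=\tau_{\ge-n}F$. By Proposition 2.2.5, it is a strict Nisnevich sheaf, $\operatorname{colim}F_n\simeq F$, and $F_n$ is $(-n)$-connective on affine log schemes with a chart. Finitely many Mayer–Vietoris sequences on $X$ give the uniform bound.

It remains to prove $(\mathbb P^\bullet,\mathbb P^{\bullet-1})$-invariance. Let $\beta$ be the admissible blow-up of $\mathbb A^1\times\mathbb A_{\mathbb N}=\operatorname{Spec}(\Lambda[a,u],\langle u\rangle)$ at the origin. With $s=a/u$, its two charts and their intersection are
$$(\Lambda[s,u],\langle u\rangle),\qquad(\Lambda[a,s^{-1}],\langle a,s^{-1}\rangle),\qquad(\Lambda[a,s^{\pm1}],\langle a,s^{-1}\rangle).$$
Tensor the resulting square of pre-log rings with an object of $\mathrm{Poly}$. The first chart contains $\{u\ne0\}$, so $(*)$ applies. By Proposition 2.2.2(2), $LG$ takes this square to a cartesian square. By sifted colimits, the same holds after tensoring with any pre-log algebra. Thus $F_n$ inverts $W\times\beta$ for all $W$. The same argument with the standard cover of $\square$ shows that $F_n$ is $\square$-invariant.

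Finally, let $d\geq2$, and blow up $(\mathbb P^d,\mathbb P^{d-1})$ along a linear $\mathbb P^{d-2}$ in the boundary. Over the standard charts and their intersections, this blow-up is an isomorphism or a product with $\beta$. Its source is a Zariski locally trivial $(\mathbb P^{d-1},\mathbb P^{d-2})$-bundle over $\square$. Induction on $d$ finishes the proof. ∎

## 3. Riemann–Zariski spaces

Throughout this section, $F\in\mathrm{logSH}^{\rm eff}(S)$ is $\mathbb A^1$-contractible. We reach $X^{\rm val}$ by a transfinite sequence of steps, each of which is locally a derived base change of toric blow-ups.

All rings to be blown up are $\Lambda$-algebras whose residue fields have bounded transcendence degree over the prime field. The spaces below therefore have bounded Krull dimension.

### 3.1. Monomial models

**Construction 3.1.1.** Let $\varpi\in A$ be a nonzerodivisor, and let $\mathcal N\subset A[1/\varpi]$ be a multiplicative submonoid containing $\varpi^{\pm1}$. Let $Z(A,\mathcal N)$ be the limit of the blow-ups of $\operatorname{Spec}A$ in the fractional ideals $(1,m_1,\dots,m_k)$ with $m_i\in\mathcal N$.

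For a point $z$, let $H_z\subset\mathcal O_z[1/\varpi]^\times$ be the group generated by $\mathcal O_z^\times$ and by those elements of $\mathcal N$ that are invertible in $\mathcal O_z[1/\varpi]$. Give $Z(A,\mathcal N)$ the log structure $\mathcal M\subset\mathcal O$ with stalks $H_z\cap\mathcal O_z$. Put $\mathfrak i_z=\bigcap_n\varpi^n\mathcal O_z$, which is an ideal of $\mathcal O_z[1/\varpi]$.

The following properties come from the charts of a blow-up and the fact that an invertible ideal of a local ring is generated by one of its given generators.

* **(Z1)** $H_z$ is totally ordered by divisibility, and every element of $\mathcal N$ lies in $H_z\cup\mathfrak i_z$.
* **(Z2)** $\mathcal O_z$ is a localization of the ring generated by $A$ and the ratios $m/m'\in\mathcal O_z$ with $m\in\mathcal N$ and $m'\in\mathcal N\cap H_z$.
* **(Z3)** The construction commutes with flat base change in $A$ and takes filtered unions of monoids to limits. For $\mathcal N\subset\mathcal N'$, the preimage of $\operatorname{Spec}\mathcal O_z$ in $Z(A,\mathcal N')$ is $Z(\mathcal O_z,\mathcal N')$.
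* **(Z4)** If $\mathcal N\subset\mathcal N'$ and every element of $\mathcal N'$ lies in $H_z\cup\mathfrak i_z$ for every $z\in Z(A,\mathcal N)$, then $Z(A,\mathcal N')=Z(A,\mathcal N)$.

We recognize charts as follows. Suppose that an integral monoid $N$, totally ordered by divisibility, maps to $H_z\cap\mathcal O_z$ and generates the group $H_z$ together with $\mathcal O_z^\times$. Then its logification is $H_z\cap\mathcal O_z$. Surjectivity follows from the total order. For injectivity, if $b$ and $bc$ have the same image, then $c$ maps to $1$, so $c=1$ in the logification.

**Definition 3.1.2.** The map $Z(A,\mathcal N')\to Z(A,\mathcal N)$ is *acyclic* if, for every smooth $A$-algebra $A'$, the map $p\colon Z(A',\mathcal N')\to Z(A',\mathcal N)$ induces an equivalence $\mathcal F\to p_*\mathcal F$.

Acyclic maps are stable under composition and filtered unions of monoids. Acyclicity is a condition on stalks. So it can be checked over the local rings of the target, and it is automatic where $\varpi$ is invertible.

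### 3.2. Toric steps

For a monoid $P$ with an element $\varpi$, let $P_\varpi$ be the face consisting of the divisors of powers of $\varpi$.

Suppose that $P=U\times\mathbb N^k$ with $U$ a group. A *tower* $\Xi\to\operatorname{Spec}P$ is a composite of blow-ups of monoschemes in which each center is the intersection of two toric divisors and lies in $\{\varpi=0\}$.

**Lemma 3.2.1.** *Let $P=U\times\mathbb N^k$ and $\varpi\in P$.*

1. *Every ideal of $P$ containing a power of $\varpi$ becomes invertible on some tower.*
2. *For every tower $\Xi$ and every animated $\Lambda[P]$-algebra $R$,*
$$LF(R,P_\varpi)\simeq\lim_{\operatorname{Spec}P'\subset\Xi}LF\big(R\otimes^L_{\mathbb Z[P]}\mathbb Z[P'],P'_\varpi\big),$$
*where the limit runs over the finite poset of affine opens.*

*Proof.* (1) We use the algorithm of [Go]. By induction on the number of generators, it suffices to treat $\mathcal O(-D)+\mathcal O(-D')$ on a tower, where $D,D'$ are effective toric divisors and $D'$ is supported in $\{\varpi=0\}$.

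Write $D-D'=D_+-D_-$ with no common components. Among intersecting pairs of a component of $D_+$ and a component of $D_-$, choose one whose multiplicities, ordered as $a\ge b$, are lexicographically maximal. Blow up its intersection, which lies in $\{\varpi=0\}$. This separates the pair. The exceptional divisor has multiplicity $a-b$, and both multiplicities of any new pair are less than $a$. So the process terminates with $D_+$ and $D_-$ disjoint, and then the ideal is invertible.

(2) By Proposition 2.2.3(1), we may drop $U$. Both sides preserve sifted colimits in $R$, so assume that $R$ is polynomial over $\Lambda[\mathbb N^k]$. By Proposition 2.2.5, the map is then $F$ applied to a morphism in $\mathrm{SmAdm}$, the boundary being $\{\varpi=0\}$. ∎

Given $P\to R$, write $Z(R,P)$ for the model defined by the image of $P[1/\varpi]$.

**Proposition 3.2.2.** *Let $P$ be a monoid with an element $\varpi$ and a map to the multiplicative monoid of $R$. Assume:*

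1. *$P$ is a filtered union of submonoids $P_i\cong U_i\times\mathbb N^{k_i}$, with the $U_i$ groups and the $k_i$ bounded;*
2. *$R\otimes^L_{\mathbb Z[P]}\mathbb Z[I]$ is discrete and $\varpi$-torsion free for every ideal $I\subset P$;*
3. *$P_\varpi$ is totally ordered by divisibility.*

*Then $Z(R,P)\to Z(R,P_\varpi)=\operatorname{Spec}(R,P_\varpi)$ is acyclic.*

*Proof.* The hypotheses pass to flat $R$-algebras. It therefore suffices to prove $LF(R,P_\varpi)\simeq\widetilde F(Z)$ for $Z=Z(R,P)$.

Let $\Xi_\infty$ be the limit of the blow-ups of $\operatorname{Spec}P$ in finitely generated ideals containing a power of $\varpi$. By Lemma 3.2.1(1), it is also the cofiltered limit of the towers over the $P_i$. It is a spectral space of finite dimension.

The diagram in Lemma 3.2.1(2) defines a sheaf on each tower. Let $\mathcal H$ be the colimit of their pullbacks to $\Xi_\infty$. Writing $P_\xi$ for the monoid at $\xi\in\Xi_\infty$, we have
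$$\Gamma(\Xi_\infty,\mathcal H)\simeq LF(R,P_\varpi),\qquad \mathcal H_\xi\simeq LF\big(R\otimes^L_{\mathbb Z[P]}\mathbb Z[P_\xi],(P_\xi)_\varpi\big).$$

A monoid $P'$ between $P$ and $P^{\rm gp}$ is a filtered union of translates of ideals of $P$. By (2), $R\otimes^L_{\mathbb Z[P]}\mathbb Z[P']$ is discrete and $\varpi$-torsion free. Hence the base changes to $R$ of the blow-ups of $\operatorname{Spec}P$ are the blow-ups of $\operatorname{Spec}R$. We get a map $q\colon Z\to\Xi_\infty$ under which the preimage of the set of generizations of $\xi$ is $\operatorname{Spec}(R\otimes_{\mathbb Z[P]}\mathbb Z[P_\xi])$.

On this scheme, $(P_\xi)_\varpi$ is a chart. This is clear if $\varpi$ is a unit of $P_\xi$. Otherwise, each element of $P$ either lies in $(P_\xi)_\varpi$ or is divisible in $P_\xi$ by all powers of $\varpi$. The monoid $(P_\xi)_\varpi$ is totally ordered and consists of ratios of elements of the first kind, so the criterion in §3.1 applies.

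By Proposition 2.2.5, the natural map $\mathcal H\to q_*\mathcal F_Z$ is an equivalence on stalks. Take global sections. ∎

To verify (1), we use that the positive cone of a totally ordered abelian group is a filtered union of finitely generated free submonoids [El].

**Corollary 3.2.3.** *Let $R$ be a local domain with finitely generated fraction field, and let $0\ne\varpi\in R$. Let $H\subset R[1/\varpi]^\times$ be a subgroup that contains $R^\times$ and $\varpi$ and is totally ordered by divisibility. For $0\ne Q\in R[1/\varpi]$, put*
$$J=\bigcup_{h\in H,\ hQ\in R}hQR.$$
*If $R/J$ is $\varpi$-torsion free, then $Z(R,HQ^{\mathbb N})\to Z(R,H)=\operatorname{Spec}R$ is acyclic.*

*Proof.* Put $M=H\cap R$. Let $P\subset H\times q^{\mathbb N}$ be the directed union of the monoids $M\times\langle hq\rangle$ with $hQ\in R$, mapping to $R$ by $q\mapsto Q$. Then $P_\varpi=M$. The group $H/R^\times$ embeds in the value group of a valuation ring of $\operatorname{Frac}R$ dominating $R$, so it has finite rank. This gives conditions (1) and (3) of Proposition 3.2.2.

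For (2), we may assume that $I$ is finitely generated. Filter it by the degree in $q$. Elements of a fixed degree are totally ordered by divisibility. For large $k$, the ideal $I_{\ge k}$ is generated in degree $k$, so $\mathbb Z[I_{\ge k}]$ is a filtered colimit of copies of $\mathbb Z[P]$. Each nonzero quotient $\mathbb Z[I_{\ge j}]/\mathbb Z[I_{\ge j+1}]$ is a filtered colimit of copies of $\mathbb Z[P]/\mathbb Z[P_{\ge1}]$. Moreover,
$$R\otimes^L_{\mathbb Z[P]}\mathbb Z[P]/\mathbb Z[P_{\ge1}]\simeq\operatorname{colim}_hR/hQR=R/J.$$
So $R\otimes^L_{\mathbb Z[P]}\mathbb Z[I]$ is a finite extension of discrete $\varpi$-torsion free modules. ∎

### 3.3. Relative curves

The torsion condition of Corollary 3.2.3 can fail for an arbitrary $Q$. We now show that it holds when polynomials are adjoined in order of degree.

**Proposition 3.3.1.** *Let $A$ be a domain with finitely generated fraction field, and let $0\ne\varpi\in A$. Suppose that $A[1/\varpi]$ is a localization of $A_0[t]$, where $(A_0,\mathfrak n,K)$ is a local domain. Assume:*

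1. *$\varpi\in A_0^\times$ or $\varpi=t$, and $\mathfrak n\subset\bigcap_n\varpi^nA$;*
2. *$A$ is a localization of a ring generated by elements $at^j$ with $a\in A_0$ and $j\in\mathbb Z$.*

*Let $\mathcal N_1$ be the monoid generated by $A_0$, $t$ and $\varpi^{-1}$. Then $Z(A,A[1/\varpi])\to Z(A,\mathcal N_1)$ is acyclic.*

*Proof.* Well-order the monic irreducible polynomials of $K[t]$ so that the degrees are nondecreasing and $t$ comes first. Choose lifts $Q_\alpha\in A_0[t]$, with $Q_0=t$. Let $\mathcal N_\alpha$ be generated by $\mathcal N_1$ and the $Q_\gamma$ with $\gamma<\alpha$.

Every element of $A_0[t]$ is congruent modulo $\mathfrak n[t]$ to an element of the union of the $\mathcal N_\alpha$. By (1) and (Z4), this union defines $Z(A,A[1/\varpi])$. So it suffices to show that each $Z(A,\mathcal N_{\alpha+1})\to Z(A,\mathcal N_\alpha)$ is acyclic.

Let $R=\mathcal O_z$ be a local ring of the target in which $\varpi$ is not a unit. Put $H=H_z$ and $Q=Q_\alpha$. By (Z1), (Z3) and (Z4), the preimage of $\operatorname{Spec}R$ is $Z(R,HQ^{\mathbb N})$. We verify the hypothesis of Corollary 3.2.3.

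*Step 1: reduction modulo $\mathfrak n$.* The ideal $\mathfrak a=\mathfrak nR[1/\varpi]$ is contained in $R$. The quotient $\bar R=R/\mathfrak a$ is a local subring of $K(t)$. Bars denote images in $K(t)$.

Suppose that $\bar R/\bar J$ is $\varpi$-torsion free, and let $\varpi x\in J$. After subtracting an element of $J$, we may assume $x\in\mathfrak a$. Write $\varpi x=hQy$ with $hQ,y\in R$. Since $\bar h\bar Q\ne0$, we have $y\in\mathfrak a$, and so $x=hQ\cdot(y/\varpi)\in J$.

It therefore suffices to prove that $\bar R/\bar J$ is $\varpi$-torsion free. We may assume $\bar J\ne\bar R$.

*Step 2: all earlier $Q_\gamma$ lie in $H$.* Otherwise some $Q_\gamma$ lies in $\mathfrak i_z$. There is only one such $\gamma$, since distinct irreducible polynomials generate the unit ideal of $K[t]$. Write $\bar Q=q\bar Q_\gamma+r$ with $r\neq0$ and $\deg r<\deg\bar Q_\gamma$. Then $r\in\bar H$, and $\bar Q/r$ is a unit of $\bar R$. This gives $\bar J=\bar R$, a contradiction.

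Let $\Gamma\subset K(t)^\times$ be generated by $K^\times$ and the $\bar Q_\gamma$ with $\gamma<\alpha$. We now have $\bar H=\bar R^\times\Gamma$. By (2) and (Z2), $\bar R$ is a localization of the subring $B$ generated by $\Gamma\cap\bar R$.

*Step 3: division with remainder.* Put $n=\deg\bar Q$. The group $\Gamma$ contains all nonzero polynomials of degree less than $n$, and it consists of units of $K[t]_{(\bar Q)}$. Let
$$\rho\colon K[t]_{(\bar Q)}\to K[t]_{<n}$$
be the additive map taking an element to its representative modulo $\bar Q$. For $f,g\in\Gamma$, write $f\sim g$ if $f/g$ lies in the group $1+\bar J$.

If $f-g=q\bar Q$ with $\deg q<n$, then $f\sim g$. Indeed, by symmetry we may assume $g/f\in\bar R$. Then $1-g/f=(q/f)\bar Q$ lies in $\bar R$, and hence in $\bar J$, because $q/f\in\Gamma\cup\{0\}$.

In particular, $fg\sim\rho(fg)$ for nonzero $f,g\in K[t]_{<n}$. It follows that the elements $h\in\Gamma$ with $h\sim\rho(h)$ form a subgroup. This subgroup contains the nonzero polynomials of degree less than $n$. It also contains each earlier $\bar Q_\gamma$ of degree $n$, since $\bar Q_\gamma-\rho(\bar Q_\gamma)=\bar Q$. So it equals $\Gamma$, and by additivity
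$$x-\rho(x)\in\bar J\qquad\text{for all }x\in B.$$

If $x\in B$ is a unit of $\bar R$, this forces $\rho(x)\ne0$. Thus $\bar R\subset K[t]_{(\bar Q)}$. The same formula shows that the kernel of $\bar R\to K[t]/(\bar Q)$ is contained in $\bar J$. The reverse inclusion holds because $\bar H$ consists of units of $K[t]_{(\bar Q)}$.

Hence $\bar R/\bar J$ embeds in the field $K[t]/(\bar Q)$, where $\bar\varpi\in\Gamma$ is nonzero. It is therefore $\varpi$-torsion free. ∎

**Proposition 3.3.2.** *Let $V$ be a $\Lambda$-algebra that is a valuation ring of a finitely generated field. Put $A_m=V[u,t_1,\dots,t_m]$ and $\varpi=u$. Then*
$$Z(A_m,A_m[1/u])\to Z(A_m,u^{\mathbb Z})=\mathbb A_{\mathbb N}\times\mathbb A^m_V$$
*is acyclic.*

*Proof.* First let $m=0$ and $P=(V-0)\times u^{\mathbb N}$. An ideal of $P$ has the form $I=\coprod_kI_ku^k$, where each nonempty $I_k$ is a directed union of principal ideals of $V-0$. Hence
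$$V[u]\otimes^L_{\mathbb Z[P]}\mathbb Z[I]\simeq\bigoplus_k(I_kV)u^k\subset V[u].$$
By Proposition 3.2.2, $Z(V[u],P)\to Z(V[u],u^{\mathbb Z})$ is acyclic.

Let $z\in Z(V[u],P)$ be a point where $u$ is not a unit. By (Z1), $\mathfrak p=V\cap\mathfrak i_z$ is a prime ideal whose complement is invertible in $\mathcal O_z[1/u]$. By (Z2), Proposition 3.3.1 applies to $\mathcal O_z$, with coefficient ring $V_{\mathfrak p}$ and $t=u$. Its monoid $\mathcal N_1$ defines $\operatorname{Spec}\mathcal O_z$ by (Z4). This proves the case $m=0$.

Assume the claim for $m$. Since $A_{m+1}=A_m[t]$ is smooth over $A_m$, the map
$$Z(A_m,A_m[1/u])\times\mathbb A^1\to Z(A_{m+1},u^{\mathbb Z})$$
is acyclic. Let $O$ be a local ring of $Z(A_m,A_m[1/u])$ in which $u$ is not a unit. Then $O[1/u]$ is local, with maximal ideal $\bigcap_n u^nO$. It remains to show that the two maps
$$Z(O[t],O[1/u][t])\to Z(O[t],O[1/u]\,t^{\mathbb N})\to Z(O[t],O[1/u])=\operatorname{Spec}O[t]$$
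are acyclic. The first is acyclic by Proposition 3.3.1.

For the second, apply Corollary 3.2.3 to $Q=t$ in a local ring $R$ of $O[t]$. If $t$ is a unit, then $J=R$. Otherwise $J=tR$, since an element of $O$ dividing $t$ in $R$ is a unit of $R$. Then $R/J$ is a localization of $O$, so it is $u$-torsion free. ∎

### 3.4. The comparison theorem

Let $V$ be as in Proposition 3.3.2 and let $X\in\mathrm{SmlSm}/V$. Let $X^{\rm val}$ be the limit of the blow-ups of $\underline X$ in finitely generated ideals that are trivial on $X^\circ$. Its log structure consists of the functions invertible on $X^\circ$. If $\underline X=\operatorname{Spec}A$ and $\partial X=\{\varpi=0\}$, then $X^{\rm val}=Z(A,A[1/\varpi])$.

The construction has two basic properties.

* **An admissible blow-up $Y\to X$ induces $Y^{\rm val}\cong X^{\rm val}$.** The preimage of $X^\circ$ is $Y^\circ$, since $Y^\circ$ is both closed and dense in it. Every proper morphism that is an isomorphism over $X^\circ$ is dominated by one of the blow-ups above [St, Tag 081T]. So the two systems are mutually cofinal.
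* **It commutes with strict étale base change.** Let $O$ be a local ring of $X^{\rm val}$ in which $\varpi$ is not a unit, and put $\mathfrak i=\bigcap_n\varpi^nO$. Then $O/\mathfrak i$ is a valuation ring. If $O\to O'$ is local and essentially étale, then $O'/\mathfrak iO'$ is a valuation ring with the same value group. Now apply (Z4).

**Theorem 3.4.1.** *For every $X\in\mathrm{SmlSm}/V$, the map $\widetilde F(X)\to\widetilde F(X^{\rm val})$ is an equivalence.*

*Proof.* Let $\mathcal K(X)$ be its fiber. Then $\mathcal K$ satisfies strict Nisnevich excision. For the term $\widetilde F(X^{\rm val})$, this is checked over the local rings of $X^{\rm val}$, using Proposition 2.2.5.

We may thus assume that $X$ is affine and strict étale over $\mathbb A_{\mathbb N}^r\times\mathbb A^m_V$. We use induction on $r$. The case $r=0$ is trivial, and $r=1$ follows from Proposition 3.3.2.

Let $r\ge2$. Put $X_0=\mathbb A_{\mathbb N}^{r-1}\times\mathbb A_V^{m+1}$, with coordinates $u_1,\dots,u_{r-1},t_0,\dots,t_m$. Let $X_1$ be its admissible blow-up along $u_{r-1}=t_0=0$. The chart $u_{r-1}=t_0s$ of $X_1$ is $\mathbb A^r_{\mathbb N}\times\mathbb A^m_V$, so $X$ is strict étale over $X_1$.

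Let $\Sigma\subset X_1$ be the intersection of the $r$ boundary components. It maps isomorphically onto a closed subscheme of $X_0$. By induction, $\mathcal K$ vanishes on the étale $X_1$-schemes that miss $\Sigma$.

Lift the affine étale $\Sigma$-scheme $X\times_{X_1}\Sigma$ to an affine étale $X_0$-scheme $X_0'$ [St, Tag 04D1], and put $X_1'=X_1\times_{X_0}X_0'$. An open subscheme of $X\times_{X_1}X_1'$ is a common étale neighborhood of $X\times_{X_1}\Sigma$ in $X$ and $X_1'$. Excision gives $\mathcal K(X)\simeq\mathcal K(X_1')$.

Finally, $X_1'$ and $X_0'$ have the same Riemann–Zariski space, and $\widetilde F(X_0')\simeq\widetilde F(X_1')$ by Lemma 3.2.1(2). So $\mathcal K(X_1')\simeq\mathcal K(X_0')$, which vanishes by induction. ∎

## 4. Admissible blow-ups over an arbitrary base

We now descend from valuation rings to $\Lambda$. The main difficulty is to pass through nilpotent thickenings, which we do with an identity for cohomology classes on $\mathbb A^3$.

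### 4.1. Restriction to the diagonal

**Lemma 4.1.1.** *Let $F\in\mathrm{logSH}^{\rm eff}(S)$, and let $c(x,y,w)\in\pi_0F(\mathbb A^3)$ vanish on the three coordinate hyperplanes. There is $e(z,x)\in\pi_0F(\mathbb A^2)$ with*
$$e(0,x)=0\qquad\text{and}\qquad c(x,x,x)=e(x^2,x).$$

*Proof.* Put $z=xy$. The open subscheme $\{x\ne0\}$ is $\mathbb A^2_{z,w}\times\mathbb G_m$. Let $a(z,x,w)$ be the class $c^+$ given there by Lemma 2.1.3(2). Define $b(z,y,w)$ in the same way on $\{y\ne0\}$. By uniqueness of the decomposition, $a$ and $b$ vanish on $z=0$ and on $w=0$.

Let $\Gamma$ be the admissible blow-up of $\mathbb A^2_{z,w}\times\mathbb G_m^{\log}$ along $z=x=0$. It is covered by
$$U=\operatorname{Spec}(\Lambda[x,y,w],\langle x\rangle),\quad U_\infty=\operatorname{Spec}(\Lambda[z,x^{-1},w],\langle x^{-1}\rangle),\quad U_0=\operatorname{Spec}(\Lambda[z,y^{-1},w],\langle z,y^{-1}\rangle),$$
and $U_0\cap U_\infty\subset U$.

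Consider the class $c-a-b$ on $U$. Its restriction to $U\cap U_\infty$ extends to $U_\infty$: the class $c-a$ extends by construction, and $b$ extends because $y=z/x$ is regular on $U_\infty$. Likewise, its restriction to $U\cap U_0$ extends to $U_0$. By two Mayer–Vietoris sequences, $c-a-b$ extends to $\Gamma$.

Since $F$ inverts $\mathrm{SmAdm}$, this extension is pulled back from $\mathbb A^2\times\mathbb G_m^{\log}$. We obtain a class $\rho(z,x,w)$ on $(\mathbb A^3,\{x=0\})$ such that
$$c=a+b+\rho\qquad\text{on }\{x\ne0\}.$$
By Lemma 2.1.3(1), $\rho$ vanishes on $z=0$ and on $w=0$.

The maps $(z,x)\mapsto(z,x,x)$ and $(z,x)\mapsto(z,x,0)$ are transversal to $\{x=0\}$. They agree on that divisor and induce the same map of normal bundles. By (F2), the class $\rho(z,x,x)$ has the same residue as $\rho(z,x,0)=0$. It therefore comes from a class $\rho'(z,x)$ on $\mathbb A^2$ with trivial log structure.

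Put $e=a(z,x,x)+b(z,x,x)+\rho'(z,x)$. Both required identities hold on $\mathbb G_m$, hence on $\mathbb A^1$ by Lemma 2.1.3(1). ∎

For $I\subset\{1,2,3\}$, let $\delta_I\colon\mathbb A^1\to\mathbb A^3$ have coordinate $x$ in the positions of $I$ and $0$ elsewhere. Let $j_0,j_2\colon\mathbb A^1\to\mathbb A^2$ be $x\mapsto(0,x)$ and $x\mapsto(x^2,x)$.

**Corollary 4.1.2.** *In $\mathrm{logSH}^{\rm eff}(S)$ there is a map $e\colon\Sigma^\infty\mathbb A^2_+\to\Sigma^\infty\mathbb A^3_+$ such that*
$$\sum_I(-1)^{3-|I|}\delta_I\simeq e\circ(j_2-j_0).$$

*Proof.* Apply Lemma 4.1.1 with $F=\Sigma^\infty\mathbb A^3_+$ and $c=\prod_{i=1}^3(\mathrm{id}-\epsilon_i)$, where $\epsilon_i$ sets the $i$th coordinate equal to zero. ∎

### 4.2. Nilpotent thickenings

**Proposition 4.2.1.** *Let $D\in\mathrm{logSH}^{\rm eff}(S)$, and assume that the spectra $D(\mathbb A^m)$ are bounded below uniformly in $m$. Let $T$ be an animated $\Lambda$-algebra, and let $\varepsilon\in\pi_0T$ satisfy $\varepsilon^2=0$. If $LD$ vanishes on all $(\pi_0T)/\varepsilon$-algebras, then it vanishes on all $T$-algebras.*

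*Proof.* The values of $LD$ on animated $\Lambda$-algebras are uniformly bounded below. If the claim fails, let $n$ be the least integer such that $\Phi=\pi_nLD$ is nonzero on some $T$-algebra.

As a functor from $T$-algebras to abelian groups, $\Phi$ preserves sifted colimits. The homotopy category of polynomial $T$-algebras is the category of polynomial $\pi_0T$-algebras. It follows that $\Phi(T')\cong\Phi(\pi_0T')$ for every $T$-algebra $T'$.

Let $R$ be a discrete $\pi_0T$-algebra. The ring $R/\varepsilon$ is the reflexive coequalizer of the evaluations $R[x]\rightrightarrows R$ at $\varepsilon$ and $0$, and $\Phi(R/\varepsilon)=0$. So every element of $\Phi(R)$ has the form $a(\varepsilon)-a(0)$ with $a\in\Phi(R[x])$.

Apply this three times. Every element of $\Phi(R)$ is then the value at $x=\varepsilon$ of
$$\sum_I(-1)^{3-|I|}\delta_I^*c\in\Phi(R[x])$$
for some $c\in\Phi(R[x,y,w])$.

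Now apply the internal Hom into $D$, followed by $L$, to Corollary 4.1.2. It shows that this class equals $c'(x^2,x)-c'(0,x)$, where $c'=e^*c\in\Phi(R[z,x])$. Its value at $\varepsilon$ is zero, since $\varepsilon^2=0$. Hence $\Phi=0$, a contradiction. ∎

### 4.3. Proof of the main theorem

**Theorem 4.3.1.** *Let $S$ be quasi-compact and quasi-separated, and let $f\colon Y\to X$ be an admissible blow-up in $\mathrm{SmlSm}/S$. Then $\Sigma^\infty Y_+\to\Sigma^\infty X_+$ is an equivalence in $\mathrm{logSH}^{\rm eff}(S)$.*

*Proof.* The question is Zariski local on $S$. By noetherian approximation ([BPØ, §3.1] and [EGA, Théorème 8.10.5]), $f$ is locally the base change of an admissible blow-up over a finitely generated ring $\Lambda$. So assume $S=\operatorname{Spec}\Lambda$.

Let $C$ be the cofiber of $\Sigma^\infty f_+$. For $F\in\mathrm{logSH}^{\rm eff}(S)$, let $D_F$ be the internal Hom from $C$ to $F$, so that
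$$D_F(W)=\operatorname{fib}\big(F(X\times W)\to F(Y\times W)\big).$$
Put $E=D_C$. We must show that $E(S)\simeq0$.

The functor $F\mapsto D_F$ preserves colimits and $\mathbb A^1$-contractibility. By (F3), it kills $\mathbb A^1$-invariant objects. Lemma 2.1.2 therefore gives:

> $(**)$ $E$ is obtained by colimits and shifts from objects $D_F$ with $F$ $\mathbb A^1$-contractible.

Composition gives unital pairings $D_F(W)\otimes E(W)\to D_F(W)$, natural in $W$. By sifted colimits, they extend to unital pairings $LD_F(T)\otimes LE(T)\to LD_F(T)$ for animated $\Lambda$-algebras $T$.

Call $T$ *null* if $1=0$ in $\pi_0LE(T)$. Every algebra over a null algebra is null, and every $LD_F$ vanishes on null algebras. If a filtered colimit is null, so is one of its terms. The zero ring is null by $(**)$. We need to show that $\Lambda$ is null.

*Step 1: valuation rings are null.* Every valuation ring over $\Lambda$ contains a valuation ring of the fraction field of the image of $\Lambda$. So it suffices to treat $V$ as in §3.4.

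Let $F$ be $\mathbb A^1$-contractible. The identification $F\simeq\widetilde F$ on $\mathrm{SmlSm}/S$ gives a map, natural in $X$,
$$L\big(F(X\times-)\big)(V)\to\widetilde F(X_V).$$
If $X=\operatorname{Spec}(R,\mathbb N^r)$, both sides are $LF(R\otimes_\Lambda V,\mathbb N^r)$, by Proposition 2.2.5 and flatness of $R$ over $\Lambda$. By Zariski descent, the map is an equivalence for every $X$. Thus
$$LD_F(V)\simeq\operatorname{fib}\big(\widetilde F(X_V)\to\widetilde F(Y_V)\big).$$
This vanishes by Theorem 3.4.1, since $Y_V^{\rm val}\cong X_V^{\rm val}$. By $(**)$, $LE(V)\simeq0$.

*Step 2: if $(\pi_0T)/I$ is null for a finitely generated nilpotent ideal $I$, then $T$ is null.* By induction, assume that $I=(\varepsilon)$ with $\varepsilon^2=0$; we allow $\varepsilon=0$. By $(**)$ and Proposition 2.3.1, $E$ is obtained by colimits and shifts from objects $D_{F_n}$ that are uniformly bounded below on affine spaces. Each $LD_{F_n}$ vanishes on $(\pi_0T)/\varepsilon$-algebras. By Proposition 4.2.1, it vanishes on $T$. So $LE(T)\simeq0$.

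*Step 3: if $T$ is discrete, $x,y\in T$, and both $T[s]/(y-xs)$ and $T[s]/(x-ys)$ are null, then $T$ is null.* By $(**)$ and Proposition 2.2.2(1), $LE\simeq E$ on smooth $\Lambda$-algebras.

Apply (F1) to the blow-up of the origin in $\mathbb A^2$, and cover the blow-up and its exceptional divisor by their standard charts. For polynomial $\Lambda[x,y]$-algebras $T$, this expresses $LE(T)$ naturally as a finite limit of spectra
$$LE(T\otimes^L_{\mathbb Z[x,y]}B_i).$$
Here the $B_i$ are the coordinate rings of the origin, the charts, and their intersections. By sifted colimits, the expression holds for all $T$.

Each $B_i$ is an algebra over $\mathbb Z[x,y,s]/(y-xs)$ or over $\mathbb Z[x,y,s]/(x-ys)$. So $\pi_0$ of each displayed algebra is null. By Step 2, the algebras themselves are null, and $LE(T)\simeq0$.

*Step 4: conclusion.* Suppose that $\Lambda$ is not null. By Step 3, we can make any two elements comparable under divisibility while keeping the ring finitely generated and not null. These rings are countable. We can therefore build a sequence
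$$\Lambda=T_0\to T_1\to T_2\to\cdots$$
of rings that are not null, such that every pair of elements of every $T_i$ eventually becomes comparable.

The colimit $T$ is not null, so it is nonzero. Its ideals are totally ordered, so $T_{\rm red}$ is a valuation ring. By Step 1, $T_{\rm red}$ is null. Hence $T/I$ is null for some finitely generated nilpotent ideal $I$. Step 2 shows that $T$ is null, a contradiction. ∎

**Corollary 4.3.2.** *Let $S$ be quasi-compact and quasi-separated. There is a symmetric monoidal equivalence*
$$\mathrm{logSH}^{\rm eff}(S)\simeq\mathrm{Shv}_{sNis}(\mathrm{SmlSm}/S,\mathrm{Spt})[\square^{-1},\mathrm{Adm}^{-1}].$$
*Every admissible blow-up in $\mathrm{SmlSm}/S$ is an equivalence in $\mathrm{logSH}(S)$, and it induces equivalences on logarithmic $\mathrm{THH}$, $\mathrm{TC}^-$, $\mathrm{TP}$ and $\mathrm{TC}$.*

*Proof.* The class $\mathrm{Adm}$ contains $\mathrm{SmAdm}$ and is stable under products. By [BPØ, Theorem 1.3.1], the right-hand side is the symmetric monoidal localization of $\mathrm{logSH}^{\rm eff}(S)$ at $\mathrm{Adm}$. These maps are already equivalences by Theorem 4.3.1.

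The assertion about $\mathrm{logSH}(S)$ follows by $\mathbb P^1$-stabilization. The four theories are objects of $\mathrm{logSH}^{\rm eff}(S)$ by [BPØ, §8.4]. ∎
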